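\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\supp}{\mathrm{supp}}

\title{Code Sparsification by Freezing Random Signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, elementary proof of the theorem of Khanna, Putterman and Sudan (SODA 2024) that every weighted linear code of dimension $k$ over $\F_q$ has a $(1\pm\eps)$-sparsifier of size $\widetilde{O}(k\log(q)/\eps^2)$. The proof gives size $O(k\log(2k/\eps)/\eps^2)$ over any field. It moves each weight up or down according to a random sign, and it freezes the support of a codeword whenever the signs on it are unbalanced. One union bound shows that at most half of the coordinates freeze. We do not count low-weight codewords, decompose the code, split the weights into classes, or use convex geometry.

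As a supplement, we replace the union bound by a textbook VC-dimension estimate and obtain the optimal size $O(k/\eps^2)$ over every field. It follows that hypergraphs on $k$ vertices have cut sparsifiers with $O(k/\eps^2)$ hyperedges.
\end{abstract}

\section{Introduction}

This paper gives a new proof that linear codes have sparsifiers of nearly linear size. We first recall the problem and the known proofs.

Bencz\'ur and Karger~\cite{BK96} showed that all cuts of a graph can be approximated using a nearly linear number of reweighted edges. The cuts of a graph are the words of a binary linear code, and Khanna, Putterman and Sudan~\cite{KPS24} discovered that the same phenomenon holds for every linear code. They deduced sparsification results for hypergraphs, Cayley graphs and constraint satisfaction problems.

\subsection{Code Sparsification}

Let $\F$ be a field. A linear code is a subspace $\calC\subseteq\F^n$, and a weighted code comes with a vector $w\in\R_{\ge0}^n$. For $c\in\calC$ we write $\supp(c)=\{i:c_i\ne0\}$ and $\wt_w(c)=\sum_{i\in\supp(c)}w_i$. The unweighted case is $w=(1,\dots,1)$.

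\begin{definition}[Code Sparsifier]
A \emph{$(1\pm\eps)$-sparsifier of size $s$} for $(\calC,w)$ is a vector $w'\in\R_{\ge0}^n$ with at most $s$ non-zero entries such that
\[
(1-\eps)\,\wt_w(c)\le\wt_{w'}(c)\le(1+\eps)\,\wt_w(c)\qquad\text{for all }c\in\calC.
\]
\end{definition}

For $\eps\ge1$ the zero vector qualifies, so we assume $0<\eps<1$. The main theorem of~\cite{KPS24} says that every weighted code of dimension $k$ over $\F_q$, whatever its length, has a $(1\pm\eps)$-sparsifier of size $\widetilde{O}(k\log(q)/\eps^2)$. Here $\widetilde{O}$ hides factors polylogarithmic in its argument.

\subsection{Motivation}

The earlier proofs that we know follow one of two routes.

The first route prepares the code so that a random sample succeeds on all codewords at once. This requires a bound, at every scale, on the number of light codewords. In~\cite{KPS24} the bound comes from a version of Karger's contraction algorithm~\cite{Kar93}, applied after dense subcodes have been removed. Recursive sampling then handles short unweighted codes, while long or weighted codes need a preliminary quadratic-size sparsifier and a decomposition into weight classes. The same authors later made this approach efficient~\cite{KPS25}. Quanrud~\cite{Qua24} obtained size $O(k\log(n)/\eps^2)$ for all matroids, also by contraction. Brakensiek and Guruswami~\cite{BG25} treated non-linear codes using Gilmer's entropy lemma. Their work was simplified by Lovett, Meka and Wang~\cite{LMW26} through an extremal bound for set families, and by Brakensiek, Guruswami and Putterman~\cite{BGP26} through contraction and decomposition.

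The second route is geometric. Basu, Kothari, Meka and Tudose~\cite{BKMT26} sparsify Cayley graphs of an abelian group $G$ to $O(\log|G|/\eps^2)$ generators, which gives size $O(k/\eps^2)$ for binary codes. Their volume estimate is short, but it feeds into two theorems of Reis and Rothvoss~\cite{RR26}. One bounds the volume of the symmetric part of a convex body, and the other finds a partial coloring in a body of large volume.

Our aim is a proof that needs neither the counting of light codewords nor the geometry.

\subsection{Main Results}

\begin{theorem}\label{thm:main}
Over any field, every weighted linear code of dimension $k\ge1$ has a $(1\pm\eps)$-sparsifier of size $O(k\log(2k/\eps)/\eps^2)$.
\end{theorem}

This contains the main theorem of~\cite{KPS24}, with no restriction on the length, the weights or the field. If $w$ is integral, so is the sparsifier that we construct. The contribution is the proof, which occupies \S\ref{sec:count} and \S\ref{sec:sparsify} and quotes no outside result.

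A sharper analysis of the same construction removes the logarithm. It uses standard facts on VC dimension and is not needed for Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:linear}
Over any field, every weighted linear code of dimension $k\ge1$ has a $(1\pm\eps)$-sparsifier of size $O(k/\eps^2)$. The implied constant is absolute.
\end{theorem}

For $\eps>1/\sqrt{k}$ this is optimal, already for the cuts of graphs~\cite{ACKQWZ16}. The binary case is due to~\cite{BKMT26}, whose bound for the group $\F_q^k$ is $O(k\log(q)/\eps^2)$. As far as we know, the bound without $\log q$ is new. Like the theorem of~\cite{KPS24}, both of our theorems are existence statements.

\subsection{Applications}

\paragraph{Hypergraphs.} Chen, Khanna and Nagda~\cite{CKN20} showed that hypergraphs on $k$ vertices have cut sparsifiers with $O(k\log(k)/\eps^2)$ hyperedges. Theorem~\ref{thm:linear} improves this to $O(k/\eps^2)$, which matches the bound of Batson, Spielman and Srivastava~\cite{BSS09} for graphs.

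\paragraph{Set Systems.} The proof of Theorem~\ref{thm:main} uses linearity in only one lemma. That lemma also holds for set systems of chain length $k$, so we recover the near-linear sparsifiers of~\cite{BGP26}, with a single logarithmic factor.

\subsection{Proof Techniques}

Suppose first that all weights are $1$. Give each coordinate a random sign, with the intention of doubling the positive coordinates and deleting the negative ones. This fails on any codeword whose signs are unbalanced. We repair the failures one at a time. While some codeword is unbalanced on the remaining coordinates, we \emph{freeze} its support at the original weight and set it aside. When no such codeword is left, the reweighting is accurate by construction.

It remains to see that few coordinates freeze. Each frozen block is unbalanced, so a large frozen set would give a long sign pattern that correlates with the random signs. But the blocks come from a chain of subspaces spanned by rows of the generator matrix, and such a chain is specified by $k$ rows. There are therefore only $n^{O(k)}$ possible patterns, too few for any of them to correlate well. General weights are handled by running the same process gradually: all weights move at unit speed, and coordinate $i$ stops once it has moved by $w_i$.

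Several ingredients are borrowed. Setting aside the supports of troublesome codewords, with the dimension limiting how often this happens, comes from~\cite{KPS24}. The role of chains of unions of supports was identified in~\cite{BG25,BGP26}. Partial colorings go back to Beck~\cite{Bec81}, and walks that freeze coordinates are familiar in discrepancy theory, for instance from~\cite{LM15}. Shrinking the support by a constant factor and summing a geometric series of errors is the outer loop of~\cite{RR26,BKMT26}, and already of Talagrand~\cite{Tal90}. What we believe to be new is to choose the set-aside coordinates \emph{after} seeing the signs, and to bound their number by counting the possible histories of the process.

\subsection{Organization}

We prove the counting bound in \S\ref{sec:count} and Theorem~\ref{thm:main} in \S\ref{sec:sparsify}. Theorem~\ref{thm:linear} is proved in \S\ref{sec:linear}, and the applications are in \S\ref{sec:apps}.

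\section{A Counting Bound for Staircases}\label{sec:count}

\subsection{Preliminaries}

We write $[m,n]=\{m,\dots,n\}$. For $\sigma\in\{\pm1\}^n$ and $A\subseteq[n]$, let $\sigma(A)=\sum_{i\in A}\sigma_i$.

\begin{definition}
Given codewords $c^1,\dots,c^r\in\calC$, let $P_j=\supp(c^j)\setminus\bigcup_{\ell<j}\supp(c^\ell)$. If every $P_j$ is non-empty, we call $(P_1,\dots,P_r)$ a \textbf{staircase}. Given also $1\le m_1\le\dots\le m_r\le n$, the sets $D_j=P_j\cap[m_j,n]$ form a \textbf{trimmed staircase}. We define
\[
\Delta(\sigma)=\max\ \sum_{j}|\sigma(D_j)|,
\]
where the maximum is over all trimmed staircases of $\calC$.
\end{definition}

\subsection{The Bound}

\begin{lemma}\label{lem:count}
A code $\calC\subseteq\F^n$ of dimension $k$ has at most $(2n)^k$ staircases, each with $r\le k$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_n\in\F^k$ be the rows of a generator matrix. Let $Z_j=[n]\setminus(P_1\cup\dots\cup P_j)$ be the set of common zeros of $c^1,\dots,c^j$, and let $V_j$ be the span of $\{g_i:i\in Z_j\}$. A codeword that vanishes on $Z_j$ vanishes at every $i$ with $g_i\in V_j$. Hence
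\[
Z_j=\{i:g_i\in V_j\}.
\]
It follows that $\F^k=V_0\supsetneq V_1\supsetneq\dots\supsetneq V_r$, so $r\le k$, and that these spaces determine the staircase.

Choose a basis of $V_r$ from among the rows, and extend it by rows to bases of $V_{r-1},\dots,V_0$ in turn. This gives a list of $k$ rows in which each $V_j$ is spanned by an initial segment. There are at most $n^k$ such lists, and at most $2^k$ choices for the set $\{\dim V_1,\dots,\dim V_r\}\subseteq\{0,\dots,k-1\}$.
\end{proof}

\begin{lemma}\label{lem:signs}
If $\calC\subseteq\F^n$ has dimension at most $k$, where $k\ge1$, then some $\sigma\in\{\pm1\}^n$ satisfies $\Delta(\sigma)\le2\sqrt{kn\ln(2n)}$.
\end{lemma}

\begin{proof}
We have $\Delta(\sigma)=\max_z\langle\sigma,z\rangle$, where $z$ ranges over the vectors $\sum_j\pm\mathbf{1}_{D_j}$. These lie in $\{0,\pm1\}^n$ because the $D_j$ are disjoint. Each is specified by a staircase together with a threshold $m_j$ and a sign for each of its at most $k$ parts, so there are at most $N=(2n)^{2k}$ of them. For uniformly random $\sigma$ and $\lambda>0$, Jensen's inequality and $\cosh\lambda\le e^{\lambda^2/2}$ give
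\[
e^{\lambda\,\E\Delta(\sigma)}\le\sum_z\E\,e^{\lambda\langle\sigma,z\rangle}\le Ne^{\lambda^2n/2}.
\]
Taking $\lambda=\sqrt{2\ln(N)/n}$ yields $\E\Delta(\sigma)\le\sqrt{2n\ln N}=2\sqrt{kn\ln(2n)}$.
\end{proof}

\section{Near-linear Size Sparsifiers for Weighted Codes}\label{sec:sparsify}

\subsection{Reweighting Algorithm}

Order the coordinates so that $w_1\le\dots\le w_n$, and put $w_0=0$. In Algorithm~\ref{alg:reweight}, $A$ is the set of coordinates that are still moving, and $\tau_i$ is the distance that coordinate $i$ has moved.

\begin{algorithm}[ht]
\caption{Reweight$(\calC,w,\sigma,\delta)$}\label{alg:reweight}
Let $A=[n]$ and $\tau=0\in\R^n$.\\
\For{$m=1,\dots,n$}{
  \While{some $c\in\calC$ has $|\sigma(A\cap\supp(c))|>\delta\,|A\cap\supp(c)|$}{
    Remove $A\cap\supp(c)$ from $A$, and call these coordinates \emph{frozen}.
  }
  Add $w_m-w_{m-1}$ to $\tau_i$ for every $i\in A$.\\
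  Remove $m$ from $A$ if it is still there.
}
\Return{whichever of $(w_i+\sigma_i\tau_i)_i$ and $(w_i-\sigma_i\tau_i)_i$ has more zeros (either one if tied)}
\end{algorithm}

Each pass of the while loop shrinks $A$, so the algorithm terminates.

\begin{claim}[Correctness]\label{clm:correct}
For any $\sigma$ and any $\delta>0$, the output $w'$ is a $(1\pm\delta)$-sparsifier for $(\calC,w)$.
\end{claim}

\begin{proof}
Let $A_m$ be the set $A$ when the while loop of round $m$ ends. Since $A_m\subseteq[m,n]$, we have $0\le\tau_i\le\sum_{m\le i}(w_m-w_{m-1})=w_i$, and so $w'\ge0$. For every $c\in\calC$, the exit condition of the loop gives
\begin{align*}
|\wt_{w'}(c)-\wt_w(c)|
&=\Big|\sum_m(w_m-w_{m-1})\,\sigma(A_m\cap\supp(c))\Big|\\
&\le\delta\sum_m(w_m-w_{m-1})\,|A_m\cap\supp(c)|
=\delta\,\wt_\tau(c)\le\delta\,\wt_w(c).\qedhere
\end{align*}
\end{proof}

\begin{claim}[Size]\label{clm:size}
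If $\Delta(\sigma)\le\delta n/2$, the output has at most $3n/4$ non-zero entries.
\end{claim}

\begin{proof}
Let $c^1,\dots,c^r$ be the codewords chosen during the whole run, with $c^j$ chosen in round $m_j$. Just before $c^j$ is chosen, $A=[m_j,n]\setminus\bigcup_{\ell<j}\supp(c^\ell)$. So the set that $c^j$ freezes is $D_j=P_j\cap[m_j,n]$. It satisfies $|\sigma(D_j)|>\delta|D_j|$, and in particular it is non-empty. Thus the $D_j$ form a trimmed staircase, and
\[
\sum_j|D_j|\le\frac1\delta\sum_j|\sigma(D_j)|\le\frac{\Delta(\sigma)}{\delta}\le\frac n2.
\]
Hence at least $n/2$ coordinates never freeze. Each of them ends with $\tau_i=w_i$, so it is a zero of one of the two candidate outputs. One candidate therefore has at least $n/4$ zeros.
\end{proof}

\subsection{Final Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\delta(n)=4\sqrt{k\ln(2n)/n}$. By Lemma~\ref{lem:signs} and the two claims, any weighted code of length $n$ and dimension at most $k$ has a $(1\pm\delta(n))$-sparsifier of size $3n/4$. Let
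\[
M=(120/\eps)^2k\qquad\text{and}\qquad s=2M\ln M=O(k\log(2k/\eps)/\eps^2).
\]
While the length exceeds $s$, pass to such a sparsifier and delete the coordinates of weight zero. This does not increase the dimension.

Read from the last step backwards, the lengths $n_0,n_1,\dots$ to which we applied a step satisfy $n_t\ge(4/3)^ts$. Since $\ln(2n)/\sqrt n$ decreases for $n\ge4$, we have $\delta(n)\le\delta(s)(s/n)^{1/4}$ for $n\ge s$. Therefore
\begin{equation}\label{eq:sum}
\sum_t\delta(n_t)\le\delta(s)\sum_{t\ge0}(3/4)^{t/4}\le15\,\delta(s).
\end{equation}
As $\ln(2s)\le2\ln M$, we have $\delta(s)\le4\sqrt{k/M}=\eps/30$, so this sum is at most $\eps/2$. Overall, the weight of each codeword is multiplied by a factor between $\prod_t(1-\delta(n_t))\ge1-\eps/2$ and $\prod_t(1+\delta(n_t))\le e^{\eps/2}\le1+\eps$.
\end{proof}

This completes the proof of the theorem of~\cite{KPS24}.

\section{Removing the Logarithmic Factor}\label{sec:linear}

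The logarithm entered only through Lemma~\ref{lem:signs}, which we now sharpen. The \emph{traces} of a set family $\calF$ on $Y$ are the sets $F\cap Y$ with $F\in\calF$. The family \emph{shatters} $Y$ if every subset of $Y$ is a trace, and its \emph{VC dimension} is the largest size of a shattered set. We use three standard facts (see~\cite[\S8.3]{Ver18}).

\begin{fact}\label{fact:vc}
Let $d\ge1$ be an integer.
\begin{enumerate}
\item (Sauer--Shelah.) A family of VC dimension at most $d$ has at most $\sum_{i\le d}\binom hi\le(eh/d)^d$ traces on a set of size $h\ge d$.
\item The halfspaces $\{u\in\R^d:\langle\lambda,u\rangle>0\}$, for $\lambda\in\R^d$, have VC dimension $d$.
\item (Dudley~\cite{Dud78}.) There is an absolute constant $K$ such that every non-empty family $\calF$ of subsets of $[n]$ with VC dimension at most $d$ satisfies $\E\max_{F\in\calF}|\sigma(F)|\le K\sqrt{dn}$ for uniformly random $\sigma\in\{\pm1\}^n$.
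\end{enumerate}
\end{fact}

Let $\calF$ consist of all sets $\bigcup_{j\in J}D_j$, where $(D_1,\dots,D_r)$ is a trimmed staircase of $\calC$ and $J\subseteq[r]$. Grouping the $D_j$ by the sign of $\sigma(D_j)$ shows that $\Delta(\sigma)\le2\max_{F\in\calF}|\sigma(F)|$.

The next proof uses two known observations. Unions of supports have small VC dimension~\cite{BG25}, and a decision list is a linear threshold function.

\begin{lemma}\label{lem:vc}
If $\calC$ has dimension at most $k$, where $k\ge1$, then $\calF$ has VC dimension at most $17k$.
\end{lemma}

\begin{proof}
Fix $Y\subseteq[n]$ of size $h\ge k$, and put $L=(eh/k)^k$. Each member of $\calF$ has the form $U\cap W$, where $U=\bigcup_{j\le r}D_j$ and $W=\bigcup_{j\in J}P_j$. We count the traces on $Y$ of the two kinds of set separately.

\emph{The sets $U$.} Since $m_1\le\dots\le m_r$, we have $U=\bigcup_j\big(\supp(c^j)\cap[m_j,n]\big)$. Suppose that these sets shatter $X$. For each $i\in X$, some $U$ meets $X$ in exactly $\{i\}$. So some codeword is non-zero at $i$ and zero at all larger elements of $X$. These $|X|$ codewords are triangular on $X$, hence independent, and $|X|\le k$. By Fact~\ref{fact:vc}(1), the sets $U$ have at most $L$ traces on $Y$.

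\emph{The sets $W$.} Define $g_i$ and $Z_j$ as in Lemma~\ref{lem:count}. By extending bases as we did there, choose $B\subseteq Y$ so that, for each $0\le j\le r$, the rows indexed by $B\cap Z_j$ are a basis for the span of the rows indexed by $Y\cap Z_j$. Since $|B|\le k$, there are at most $L$ possible sets $B$.

For $i\in Y$, let $B(i)\subseteq B$ index the non-zero coefficients in the expansion of $g_i$ in the basis $(g_b)_{b\in B}$. This set depends only on $B$ and $i$, and $i\in Z_j$ if and only if $B(i)\subseteq Z_j$. Consequently $i\in P_j$ exactly when $P_j$ is the first part of the staircase that meets $B(i)$.

For $b\in B\cap P_j$, put $\lambda_b=(k+1)^{-j}$ if $j\in J$ and $\lambda_b=-(k+1)^{-j}$ otherwise. For $b\in B\cap Z_r$, put $\lambda_b=0$. In the sum $\sum_{b\in B(i)}\lambda_b$, the terms from the first part that meets $B(i)$ share a sign and outweigh all other terms together. If no part meets $B(i)$, the sum is zero. Hence
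\[
W\cap Y=\{i\in Y:\langle\lambda,\mathbf{1}_{B(i)}\rangle>0\}.
\]
By Fact~\ref{fact:vc}(1) and (2), each $B$ accounts for at most $L$ traces. So the sets $W$ have at most $L^2$ traces on $Y$.

If $\calF$ shatters $Y$, we conclude that $2^h\le L^3$. With $x=h/k$ this reads $2^x\le(ex)^3$, which is false for $x\ge17$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
By Lemma~\ref{lem:vc} and Fact~\ref{fact:vc}(3), some $\sigma$ has $\Delta(\sigma)\le2K\sqrt{17kn}$. Claims~\ref{clm:correct} and~\ref{clm:size} then apply with $\delta(n)=4K\sqrt{17k/n}$. Iterate as in the proof of Theorem~\ref{thm:main}, now with $s=17(120K/\eps)^2k$. Inequality~\eqref{eq:sum} still holds and $\delta(s)=\eps/30$, so the result is a $(1\pm\eps)$-sparsifier of size $s=O(k/\eps^2)$.
\end{proof}

\section{Applications to Hypergraphs and Set Systems}\label{sec:apps}

\subsection{Hypergraph Cut Sparsifiers}

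A vertex set $S$ \emph{cuts} a hyperedge if the hyperedge meets both $S$ and its complement. We use the encoding of~\cite{KPS24}, taken over the rationals.

\begin{corollary}
Every weighted hypergraph on $k$ vertices has a reweighted sub-hypergraph with $O(k/\eps^2)$ hyperedges that preserves the weight of every cut to within a factor $1\pm\eps$.
\end{corollary}

\begin{proof}
Fix a vertex $v_e$ in each hyperedge $e$, and encode $x\in\mathbb{Q}^k$ by the word with entries $c_e=\sum_{v\in e}(x_v-x_{v_e})$. This is a linear code of dimension at most $k$. If $x$ is the indicator vector of $S$, the non-zero terms of $c_e$ share a sign, so $c_e\ne0$ exactly when $S$ cuts $e$. Now apply Theorem~\ref{thm:linear}.
\end{proof}

\subsection{Set Systems of Bounded Chain Length}

A family $\mathcal{S}$ of subsets of $[n]$ has \emph{chain length} at most $k$ if every chain $\emptyset\subsetneq U_1\subsetneq\dots\subsetneq U_r$ of unions of members of $\mathcal{S}$ has $r\le k$. Sparsifiers and staircases are defined as before, with the members of $\mathcal{S}$ in place of the supports of codewords.

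\begin{corollary}
Every weighted set system of chain length at most $k$ has a $(1\pm\eps)$-sparsifier of size $O(k\log(2k/\eps)/\eps^2)$.
\end{corollary}

\begin{proof}
Deleting coordinates does not increase the chain length, so only Lemma~\ref{lem:count} needs a new proof. Call a set \emph{closed} if its complement is a (possibly empty) union of members of $\mathcal{S}$. Intersections of closed sets are closed, and a staircase is determined by the chain of closed sets $Z_r\subsetneq\dots\subsetneq Z_0=[n]$, where $r\le k$.

Start at the smallest closed set. Repeatedly add one new element and pass to the smallest closed superset, taking the element from $Z_r$ while this is possible, then from $Z_{r-1}$, and so on. This visits every $Z_j$ and reaches $[n]$ within $k$ steps. There are at most $n^k$ such sequences of elements, and at most $2^k$ choices for the times at which $Z_r,\dots,Z_1$ are visited.
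\end{proof}

\section{Conclusions}

The existence of near-linear size code sparsifiers follows from one count of chains of subspaces and one choice of random signs. With a standard VC bound, the same construction has linear size over every field.

Algorithm~\ref{alg:reweight} must search for an unbalanced codeword, and we do not know how to do this efficiently. Polynomial-time constructions are known if logarithmic factors are allowed~\cite{Qua24,KPS25}. Can the size $O(k/\eps^2)$ be achieved in polynomial time?

\end{document}
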